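\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\E{\mathbf{E}}
\def\M{\mathcal{M}}
\def\strip{\mathcal{S}}
\def\eps{\varepsilon}
\def\vt{\vartheta}

\begin{document}

\title{An Upper Bound for the Conductivity Exponent\\ in 2-d Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the conductivity exponent $t'=t/\nu$ of critical site percolation
on the triangular lattice satisfies $t'<1.0467$. The best published upper bound
is smaller than $4/3$ by an unspecified amount, while simulations give
$0.9826\pm0.0008$. The proof uses a hierarchical trial current. Each blob is cut
along its hyperbolic geodesic, and each half is reduced to a chain of smaller
blobs which receives half of the current. The second of these steps is solved
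exactly by means of Liouville quantum gravity, and the first is controlled by
convexity. For random walks on the incipient infinite cluster we obtain
$d_w<2.943$ and $d_s>1.288$.
\end{abstract}

\section{Introduction}

Two exponents describe how a critical percolation cluster in the plane carries
current. One is the dimension $D_b$ of the backbone. The other is the exponent
$t'=t/\nu$ in the law $R_L\sim L^{t'}$ for the resistance of an $L\times L$
sample between two bus bars. Grassberger's simulations on the square lattice
\cite{grass} gave $D_b=1.6432\pm0.0008$ and $t'=0.9826\pm0.0008$. The backbone
dimension has since been found exactly on the triangular lattice, where
$D_b=1.643333\ldots$ is a transcendental number \cite{nqsz}; see
\cite{sxz,cai} for further exact results. No formula is known for $t'$.

Even the existence of $t'$ was established only recently. Consider site
percolation at $p=1/2$ on the triangular lattice, with a unit resistor between
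any two adjacent open sites. Let $R_L$ be the resistance between opposite sides
of an $L\times L$ rhombus. Dankovi\'c, Markering, Miller and Yuan
\cite[Cor.~1.2]{dmmy} proved that, given that the sample spans, the mean and
all quantiles of $R_L$ are $L^{t'+o(1)}$. Here $t'$ is the scaling exponent of
the continuum resistance metric of Miller and Yuan \cite{my}.

The published bounds on its value are $3/4\le t'<4/3$. The lower bound counts
the singly connected bonds \cite{coniglio,my}. The upper bound sends the whole
current along one path: the lowest crossing gives $4/3$, and the shortest
crossing is shorter by an unspecified power \cite{dhs}. No single path can give
less than the shortest path exponent, which is numerically $1.131$ \cite{zhou}.
To come close to the simulations one has to use parallel paths on all scales.
We do this here, with the following result.

\begin{theorem}
Let $b$ be the root in $(1/3,1/2)$ of
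\be
  \sin\big(\pi(b-\tfrac13)\big)=\frac{\sqrt3}{4}\,2^{(1-b)(1-3b/2)} .
  \label{root}
\ee
For critical site percolation on the triangular lattice,
\be
  t'\;\le\;\zeta:=\tfrac52\,b-\tfrac34\,b^2\;<\;1.0467 .  \label{main}
\ee
\end{theorem}

On this interval the left side of eq.~(\ref{root}) increases and the right side
decreases. They are $0.4726$ and $0.4755$ at $b=0.49$, and $0.47532$ and
$0.47520$ at $b=0.491$. Thus $0.49<b<0.491$, which gives $1<\zeta<1.0467$.

The trial current is an average over random paths, a standard way to apply
Thomson's principle \cite{lp}. It is organized in chains of links and blobs, as
in the picture of Stanley and Coniglio \cite{stanley,coniglio}. Our blobs are
chosen so that their interiors remain unexplored, and the construction can
therefore be repeated inside each of them. To count them we extract a moment of
SLE from the conformal welding of quantum disks. This technique is due to Ang,
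Holden and Sun \cite{weld,integ}, and it also underlies the exact backbone
dimension \cite{nqsz}.

The blobs are constructed and counted in sec.~2. The current is estimated in
sec.~3, and consequences are discussed in sec.~4. We use without further
reference the Russo--Seymour--Welsh (RSW) and van den Berg--Kesten (BK)
inequalities, Koebe's distortion theorem and Beurling's estimate. Positive
constants $c,C$ may change from line to line.

\section{Backbones}

We take the lattice spacing to be $1/L$, so that the rhombus has unit size.
Let $\strip=\mathbb{R}\times(0,\pi)$. For a simply connected domain with two
marked boundary points, let $\psi$ be a conformal map from $\strip$ onto it
which sends the ends of the strip to these points. At $z=\psi(x+i\vt)$ the
conformal radius is $r=2|\psi'|\sin\vt$, and we call $\vt$ the \emph{angle} of
$z$. The side $\vt=0$ is the \emph{base} and the side $\vt=\pi$ is the
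\emph{top}. Thus $\vt/\pi$ is the harmonic measure of the top. The line
$\vt=\pi/2$ is the \emph{geodesic}.

\paragraph{The hierarchy.}
A \emph{blob} is a domain bounded by two open self-avoiding paths which share
only their end points, the terminals. A \emph{chain} is a sequence of blobs and
single bonds, joined end to end and otherwise disjoint. It has an upper and a
lower boundary path. It also has an \emph{axis}, made of its single bonds and
the geodesics of its blobs.

Let $B$ be the disk of radius $1/8$ at the center of the rhombus. The initial
blob $D_0$ is bounded by the outermost lattice circuit in $B$, with a leftmost
and a rightmost site as terminals. During the construction we treat the sites
of this circuit as open. The current of sec.~3 will stay away from them.

The geodesic $g$ of a blob cuts it into two halves. Let $H$ be one of them, and
take the open path $P$ on its boundary as its base. Among the open
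self-avoiding paths in $H\cup P$ between the terminals, let $P'$ be the one
closest to $g$, i.e.\ the one which encloses the largest region with $P$. It
exists because $P$ itself is such a path. The paths $P$ and $P'$ bound a chain,
whose blobs we call the children of $H$. Their bases lie on $P$.

We now define a chain $C_w$ with axis $\Gamma_w$ for every finite word $w$ in
the letters $+$ and $-$. For the empty word it is $D_0$. To obtain $C_{w+}$ (or
$C_{w-}$) we replace each blob of $C_w$ by the chain constructed in its upper
(or lower) half. The blobs of all $C_w$ with $|w|=k$ are disjoint and form
generation $k$. Let $F_w$ be the union of $\partial D_0$ and the axes of all
proper prefixes of $w$. The hierarchy has three properties.

\begin{itemize}
\item[(a)] Given the construction up to generation $k$, the sites inside the
blobs of generation $k$ are independent and open with probability $1/2$.
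\item[(b)] Each site of the upper path of $C_w$ is either within $2/L$ of
$F_w$, or has a neighbor on the upper side of that path from which a closed
path leads to within $2/L$ of $F_w$. The same holds below the lower path.
\item[(c)] Chains whose words begin with $w+$ lie on or above $\Gamma_w$.
Those whose words begin with $w-$ lie on or below it.
\end{itemize}

Property (c) is immediate. The other two follow by induction from the usual
properties of a lowest crossing. Whether $P'$ equals a given path depends only
on the sites on that path and between it and $g$. If the closed clusters next
to a site of $P'$ on the side of $g$ did not reach $g$, their open boundary
would give a path closer to $g$.

We measure the size of generation $k$, with a cutoff $\rho>0$, by
\be
  A_k=\sum_{D}\int_D r^{\zeta-2}\,\chi(\vt)\,1_{\{r\ge\rho/2\}}\,d^2z .
  \label{Ak}
\ee
The sum runs over the blobs of generation $k$, the quantities $r$ and $\vt$
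refer to $D$, and $\chi$ is the indicator of $[\pi/3,2\pi/3]$. A round blob
contributes about the power $\zeta$ of its diameter. Since each blob will carry
the current $2^{-k}$, we want to show that $A_k$ grows no faster than $4^k$.

\paragraph{The continuum limit.}
Passing from a blob to the half containing $z$ multiplies $r$ by $|\cos\vt|$
and changes the angle to $2\min(\vt,\pi-\vt)$. For functions $f\ge0$ on
$(0,\pi)$ we therefore put
\be
  (Tf)(\vt)=|\cos\vt|^{\zeta-2}\,f\big(2\min(\vt,\pi-\vt)\big),
\ee
and $(Tf)(\pi/2)=0$. For the second step, run a chordal SLE$_6$ between the
ends of $\strip$. Call a component $U$ of its complement a \emph{bead} if
$\partial U$ contains an interval of $\mathbb{R}$. This interval is the base of
$U$. We put
\be
  (Sf)(\vt)=\E\sum_{U\ni i\vt}
  \Big(\frac{r_U(i\vt)}{r_\strip(i\vt)}\Big)^{\zeta-2}f\big(\vt_U(i\vt)\big),
\ee
where the sum over beads has at most one term.

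\begin{lemma}\label{limit}
For fixed $k$ and $\rho$,
$\ \limsup_{L\to\infty}\E A_k\le\int_B r_B^{\zeta-2}\,
\big((TS)^k\chi\big)(\vt_B)\,d^2z$.
\end{lemma}

\begin{proof}
Fix $z\in B$. Its state in generation $k$ is the pair $(r,\vt)$ in the blob
containing it, or $\dagger$ if there is no such blob. We compactify the state
space by letting states with $r\to0$ or $\sin\vt\to0$ converge to $\dagger$.
The continuum step passes to a half and then to a bead, and it leaves $\dagger$
fixed. We show that if the states of a sequence of lattice blobs converge as
$L\to\infty$, then the law of the next state converges to that given by the
continuum step. By (a) and induction, the state in generation $k$ then
converges in law. The integrand in eq.~(\ref{Ak}) is a bounded upper
semicontinuous function of the state, so the lemma follows from Fatou's lemma.

Let $H$ be the half containing $z$. If its conformal radius tends to zero there
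is nothing to prove. Suppose next that the radius stays positive and the
harmonic measure of $g$ tends to zero. By the length--area inequality, a
crosscut of diameter $o(1)$ separates $g$ from $z$. By RSW, with probability
tending to one, an open arc of diameter $o(1)$ with both ends on $P$ separates
this crosscut from $z$. The top of the child containing $z$ lies on or beyond
this arc. Its harmonic measure therefore tends to zero, and the next state
tends to $\dagger$.

In the remaining case the state in $H$ has a limit different from $\dagger$.
We may replace $H$ by the component of $z$ in the union of the lattice
triangles which it contains, since by Beurling's estimate this changes the
state by $o(1)$. Map it to the unit disk, with $z$ going to $0$, and consider
the percolation interface for an open base and a closed top. Its image
converges in law to SLE$_6$ \cite{smirnov,cn}; for general domains converging
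in the sense of Carath\'eodory see \cite{ks,bcl}. We may assume that the
convergence is almost sure. The path $P'$ runs within $O(1/L)$ of the
interface, and the interface does not enter the children.

Suppose that $0$ lies in a bead $U$. Take a compact connected set in the union
of $U$ and the interior of its base, containing $0$ and a point of the base. It
eventually avoids $P'$, and so it belongs to the child containing $0$ together
with the base of that child. On the other hand, every point of the SLE curve is
a limit of points outside this child. The child thus converges to $U$ in the
sense of Carath\'eodory, and $r$ converges. A Brownian motion from $0$ leaves
$U$ either at a point of the base away from the curve, or at a point of the
curve away from the base. By Beurling's estimate it leaves the child near the
same point, hence through the corresponding side, with probability tending to
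one. So $\vt$ converges too.

If $0$ lies in another component, the Brownian motion hits the SLE curve before
it comes near the base. In a child containing $0$, if there is one, the
harmonic measure of the base then tends to zero. The state again tends to
$\dagger$.
\end{proof}

\paragraph{An exact eigenfunction.}
We use the abbreviations
\be
  \tau=(1-b)(1-\tfrac32b),\qquad q=\tfrac32b-\tfrac12,\qquad
  m=\frac{\sin(\pi/3)}{\sin(2\pi q/3)} .
\ee
With them, eq.~(\ref{root}) reads $2^{1+\tau}m=4$.

\begin{lemma}\label{eigen}
There is a random measure $\mu$ on $\mathbb{R}$ such that
\be
  \Lambda(x+i\vt)=\int\frac{\mu(du)}{(\cosh(x-u)+\cos\vt)^{b}},\qquad
  Z(\vt)=\E\,\Lambda(x+i\vt)^{-q}   \label{Z}
\ee
are finite and positive, and $Z$ does not depend on $x$. The function
$j(\vt)=Z(\vt)\,(\sin\vt)^{-1-\tau}$ satisfies
\be
  \int_0^\pi j\,Sf\,d\vt=m\int_0^\pi j\,f\,d\vt\qquad\text{for all }f\ge0 .
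  \label{jS}
\ee
\end{lemma}

For the proof we need some facts about Liouville quantum gravity with
$\gamma=\sqrt{8/3}$ and $Q=\gamma/2+2/\gamma$. A quantum surface is a domain
with a field $h$, up to conformal changes of coordinates
$h\mapsto h\circ\psi+Q\log|\psi'|$. Its boundary length is $e^{\gamma h/2}du$.
Let $\M_W$ be the infinite measure on two-pointed quantum disks of weight $W$
\cite{weld}, and let $\ell,\ell'$ be the lengths of the top and the base. The
following statements hold up to constant factors.

\begin{itemize}
\item[(i)] Place a sample of $\M_2$ in $\strip$, with a horizontal shift
distributed by Lebesgue measure. Its field is then
$h_0(z)-(Q-\gamma)|\mathrm{Re}\,z|+h_1$. Here the constant $h_1$ has density
$e^{(\gamma-Q)h_1}$, and $h_0$ is an independent centered Gaussian field with
covariance
\[
  G(z,z')=-\log|e^z-e^{z'}|-\log|e^z-e^{\bar z'}|
          +2(\mathrm{Re}\,z)_++2(\mathrm{Re}\,z')_+ .
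\]
See \cite[Sec.~2]{integ} or \cite[Sec.~3.2]{ars}.
\item[(ii)] A sample of $\M_{2/3}$ is the string of disks formed by a Poisson
process of intensity $du\times\M_2$ on $0<u<u_0$, where $u_0$ is distributed by
Lebesgue measure \cite[Sec.~2]{weld}.
\item[(iii)] The density of $(\ell,\ell')$ is $(\ell+\ell')^{-5/2}$ under
$\M_2$. Under $\M_{4/3}$ it is
$K(\ell,\ell')=(\ell\ell')^{1/2}(\ell^{3/2}+\ell'^{\,3/2})^{-2}$
\cite[Sec.~7]{weld}.
\item[(iv)] Cutting a sample of $\M_2$ along an independent
SLE$_{8/3}(-2/3;-4/3)$ gives the measure
$\int_0^\infty\M_{4/3}(\,\cdot\,,y)\times\M_{2/3}(y,\,\cdot\,)\,dy$, where $y$
is the length of the common side \cite[Thm.~2.2]{weld}.
\end{itemize}

By SLE duality \cite{zhan,ig}, the lower boundary of SLE$_6$ in $\strip$ is the
curve in (iv), with the weight $-4/3$ on its lower side. The disks which make
up the sample of $\M_{2/3}$ are therefore our beads.

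\begin{proof}[Proof of Lemma \ref{eigen}]
Let $\alpha=2b/\gamma$, so that $\zeta=\alpha Q-\alpha^2/2$ and
$\alpha+\gamma-Q=\gamma q/2$. Under a change of coordinates the Gaussian chaos
measure $e^{\alpha h}d^2z$ acquires the factor $|\psi'|^{\zeta-2}$. Hence
\[
  \Phi_f(U)=\int_U f(\vt_U)\,r_U^{\zeta-2}\,e^{\alpha h}d^2z
\]
depends only on the quantum surface $U$. For a weight $\omega(\ell)\ge0$ write
$\hat\omega(q)=\int_0^\infty\omega(\ell)\,\ell^{q-1}d\ell$. We first show that
\be
  \int\omega(\ell)\,\Phi_f\,d\M_2=c_1\,\hat\omega(q)\int_0^\pi j\,f\,d\vt ,
  \label{onept}
\ee
where $c_1$ depends neither on $f$ nor on $\omega$.

The left side is proportional to the mean per unit length of the strip for the
field in (i). By Girsanov's theorem, weighting with $e^{\alpha h(z)}$ at
$z=x+i\vt$ shifts $h_0$ by $\alpha G(z,\cdot)$ and produces the factor
\[
  (2\sin\vt)^{-\alpha^2/2}\,e^{\alpha(\alpha+\gamma-Q)|x|}\,e^{\alpha h_1} .
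\]
On the top side, $G(z,u+i\pi)=|x|+|u|-\log[2\cosh(x-u)+2\cos\vt]$. Let $\mu_0$
be the length measure there of the field in (i) with $h_1=0$, and put
$\mu(du)=e^{b|u|}\mu_0(du)$. After the shift we have
$\ell=2^{-b}e^{\gamma h_1/2+b|x|}\Lambda(z)$. The integral over $h_1$ therefore
gives a constant times $\hat\omega(q)\,e^{-bq|x|}\Lambda(z)^{-q}$. The two
exponentials in $|x|$ cancel because $bq=\alpha(\alpha+\gamma-Q)$. The powers
of $\sin\vt$ add up to $\zeta-2-\alpha^2/2=-1-\tau$.

Locally uniformly in $z$, $\Lambda(z)$ is comparable to the total mass of
$\mu_0$. This mass is finite and, as for any Gaussian chaos, has finite negative
moments. So $\E\Lambda^{-q}$ is finite, positive and smooth. It does not depend
on $x$, because the measure in (i) is invariant under shifts. This proves
eq.~(\ref{onept}).

Now take $\omega(\ell)=e^{-\ell}$, draw an independent SLE$_6$ on a sample of
$\M_2$, and integrate $\omega(\ell)\sum_U\Phi_f(U)$, where the sum runs over
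the beads. If we average first over the curve, we obtain
$\int\omega(\ell)\,\Phi_{Sf}\,d\M_2$.

We can also use (iv). By (ii) and the Palm formula, a sample of $\M_{2/3}$ with
one disk singled out consists of a sample of $\M_2$ between two independent
samples of $\M_{2/3}$. By (iii) the top length of one disk has density
$\ell^{-3/2}$. The top length of a string is thus a stable subordinator of
index $1/2$ at a Lebesgue distributed time, and it has density $\ell^{-1/2}$.
The total top length $s$ of two strings has constant density. Consequently
\be
  \int\omega(\ell)\,\Phi_{Sf}\,d\M_2=\int\omega_1(\ell)\,\Phi_f\,d\M_2 ,
  \label{two}
\ee
with
\[
  \omega_1(y)=c_2\int_0^\infty\!\!\int_0^\infty
     \omega(\ell)\,K(\ell,y+s)\,ds\,d\ell .
\]
The constant $c_2$ does not depend on the functional which is summed over the
beads. For any $0<v<3/2$,
\be
  \frac{\hat\omega_1(v)}{\hat\omega(v)}
  =\frac{c_2}{v}\int_0^\infty\frac{y^{v+1/2}\,dy}{(1+y^{3/2})^2}
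  =\frac{4\pi c_2}{9\,\sin(2\pi v/3)} .   \label{mellin}
\ee

To find $c_2$ we replace $\Phi_f(U)$ by the base length of $U$. These lengths
add up to the base length of the whole disk. By (iii),
$\int\omega(\ell)\,\ell'\,d\M_2$ is proportional to $\hat\omega(1/2)$. The
ratio (\ref{mellin}) is therefore $1$ at $v=1/2$, and so it is $m$ at $v=q$.
Inserting eq.~(\ref{onept}) on both sides of eq.~(\ref{two}) gives
eq.~(\ref{jS}).
\end{proof}

\paragraph{The cost of cutting.}
We have no closed form for $Z$, but the representation (\ref{Z}) is enough to
estimate the effect of $T$.

\begin{lemma}\label{cut}
For all $f\ge0$ we have $\int j\,Tf\,d\vt\le2^{1+\tau}\int j\,f\,d\vt$.
Moreover $j(\vt)\ge c\,(\sin\vt)^{\zeta-2}$.
\end{lemma}

\begin{proof}
Let $\lambda=bq$ and $\beta=3b^2/4=\zeta-1+\tau$. Then $0<\lambda<1$, and
$b<1/2$ implies $\beta\ge3\lambda/2$. Write $y=\cos(\vt/2)$ and
$\bar Z(\vt)=\frac12[Z(\vt/2)+Z(\pi-\vt/2)]$. A change of variables gives
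\[
  \int j\,Tf\,d\vt=2^{1+\tau}\int
  y^{\beta}\,\frac{\bar Z(\vt)}{Z(\vt)}\;j\,f\,d\vt .
\]
It is therefore sufficient to prove
\be
  y^{3\lambda/2}\,\bar Z(\vt)/Z(\vt)\le1 .   \label{need}
\ee

We use two properties of $Z$. First, $\cosh\ge1$ gives
$0\le\partial_\vt\log\Lambda\le b\tan(\vt/2)$. Hence
$-\lambda\tan(\vt/2)\le(\log Z)'\le0$, so that
\be
  1\le\frac{Z(\vt')}{Z(\vt)}\le
  \Big(\frac{\cos^2(\vt'/2)}{\cos^2(\vt/2)}\Big)^{\lambda}
  \qquad\text{for }\vt'\le\vt .    \label{ratio}
\ee
Second, $\sin\vt/(\cosh(x-u)+\cos\vt)$ is a positive harmonic function of
$x+i\vt$. Since $b<1$, the function $\Lambda\sin^b\vt$ is superharmonic, and
its power $-q$ has a subharmonic logarithm. Averages preserve this property.
The average does not depend on $x$, so $\log Z-\lambda\log\sin\vt$ is convex in
$\vt$. In particular it is bounded below, which gives the stated lower bound on
$j$. Its slope at $\pi/2$ is at least $-\lambda$, and therefore
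\be
  (\log Z)'\ge-\lambda\,(1-\cot\vt)\qquad\text{for }\vt\ge\pi/2 .
  \label{slope}
\ee

If $1/2\le y\le1$, then $\pi-\vt/2\ge\vt$. By eq.~(\ref{ratio}) and the
concavity of the power $\lambda$, the left side of (\ref{need}) is at most
$[(1+y+2y^2)/(4\sqrt y)]^\lambda$. The convex function $1+y+2y^2-4\sqrt y$ is
not positive at $y=1/2$ and $y=1$, so (\ref{need}) holds.

If $1/4\le y\le1/2$, both arguments in $\bar Z$ are at most $\vt$. The same
reasoning bounds the left side by $(2\sqrt y)^{-\lambda}\le1$.

Finally let $y\le1/4$, i.e.\ $\vt\ge\vt_0=2\arccos(1/4)$. Then
$v=\tan(\vt/2)\ge\sqrt{15}$, so $1-\cot\vt=1+v/2-1/(2v)\le3v/4$. By
eq.~(\ref{slope}), $y^{-3\lambda/2}Z(\vt)$ is nondecreasing in this range, and
hence at least $8^\lambda Z(\vt_0)$. Both arguments in $\bar Z$ are smaller than
$\vt_0$, so eq.~(\ref{ratio}) and concavity give
$\bar Z(\vt)\le8^\lambda Z(\vt_0)$. This completes the proof of (\ref{need}).
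\end{proof}

For the map from $\strip$ to the disk $B$ we have $|\psi'|\le Ce^{-|x|}$. The
integral in Lemma~\ref{limit} is therefore at most
$C\int(\sin\vt)^{\zeta-2}\,(TS)^k\chi\,d\vt$. By Lemmas~\ref{eigen} and
\ref{cut} this is at most $C(2^{1+\tau}m)^k\int j\chi\,d\vt$. We arrive at
\be
  \limsup_{L\to\infty}\E A_k\le C\,4^k ,   \label{growth}
\ee
with $C$ independent of $k$ and $\rho$.

The growth factor $2^{1+\tau}m$, viewed as a function of $b$, can be checked at
two points. It diverges at $b=1/3$, where $5b/2-3b^2/4=3/4$ is the dimension of
the singly connected bonds. At $b=2/3$ it equals $2$, the factor by which the
number of chains grows. There $5b/2-3b^2/4=4/3$ is the dimension of their
boundary paths.

\section{Conductivity}

We now look at the hierarchy with a resolution $\eps$, and put
\[
  n=\lceil\log_2(1/\eps)\rceil,\qquad N=n^2,\qquad\rho=\eps/N .
\]
An event holds \emph{with high probability} if its probability tends to one
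when first $L\to\infty$ and then $\eps\to0$. A point of $\Gamma_w$ is
\emph{wide} if it lies in a blob of $C_w$, at distance at least $\rho$ from the
boundary of that blob. Eq.~(\ref{growth}) controls only the wide points, so we
first show that there are enough of them.

\begin{lemma}\label{wide}
With high probability the following holds for all words $w$. If $u\in\Gamma_w$
has distance more than $\eps$ from $F_w$, then $\Gamma_w$ has a wide point
within distance $\eps/2$ of $u$.
\end{lemma}

\begin{proof}
Suppose that this fails, and follow $\Gamma_w$ from $u$ to distance $\eps/2$.
Both boundary paths of $C_w$ pass within $C_0\rho$ of every point $z$ of this
arc, where $C_0$ is an absolute constant. This is trivial at single bonds and
terminals. On a geodesic it follows from Beurling's estimate, because both
sides have harmonic measure $1/2$. The upper path provides two open arms from
radius $2C_0\rho$ to radius $\eps/4$ around $z$. Property (b) provides two
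closed arms. These are disjoint, since one stays above the chain and the other
below it.

Fix a large integer $M$. Call a point thin if it has four such arms from radius
$2C_0\rho$ to radius $M\rho$. Tile the plane with squares of side $M\rho$. A
tile is bad if a path of thin points joins it to the boundary of the
surrounding $3\times3$ block of tiles. In that case at least $M$ of the $9M^2$
squares of side $\rho$ in the block contain a thin point. For each of them this
has probability at most $M^{-5/4+o(1)}$ in the limit $L\to\infty$, by the value
of the four-arm exponent \cite{sw}. A tile is therefore bad with probability at
most $M^{-1/4+o(1)}$.

The range of dependence is a fixed number of tiles. For large $M$, the Peierls
argument shows that a connected set of bad tiles of diameter $\eps/4$ meets $B$
with probability at most $C\rho^{-2}e^{-c\eps/\rho}$. This tends to zero, while
the arc above would produce such a set.
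\end{proof}

Choose a word of length $n$ uniformly at random and take the upper path of its
chain. For a square $X$ of the grid with mesh $\eps$, let $I(X)$ be the
probability, given the configuration, that this path meets $X$.

\begin{lemma}\label{overlap}
For every $\delta>0$ we have $\sum_XI(X)^2\le\eps^{-\zeta-\delta}$ with high
probability.
\end{lemma}

\begin{proof}
The sum is the mean number of squares met by both of two independent paths.
Equal words contribute at most $C2^{-n}\eps^{-2}\le C/\eps$. Otherwise the words
have a longest common prefix, which equals a given $w$ with probability less
than $4^{-|w|}$. By (c), a square met by both paths then meets $\Gamma_w$ or
$\partial D_0$.

Let $|w|=k<n$. Write $\Gamma^i$ for the axis of the prefix of length $i$, and
$\Gamma^{-1}=\partial D_0$. For $v\in\Gamma_w$ take the smallest $i\ge-1$ with
$\mathrm{dist}(v,\Gamma^i)\le(k-i)\eps$. If $i\ge0$, the point of $\Gamma^i$
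nearest to $v$ has distance more than $\eps$ from all earlier curves, and
Lemma~\ref{wide} applies to it. Every point of $\Gamma_w$ is thus within $n\eps$
of $\partial D_0$ or of a wide point on one of $\Gamma^0,\dots,\Gamma^k$.

Let $V_w$ be the number of squares containing a wide point of $\Gamma_w$. A
word of length $i$ has $2^{k-i}$ extensions of length $k$, and
$\sum_{k\ge i}2^{k-i}4^{-k}=2\cdot4^{-i}$. Hence
\[
  \sum_XI(X)^2\le Cn^2\Big(\eps^{-1}+\sum_{|w|<n}4^{-|w|}V_w\Big).
\]

To estimate $V_w$, represent each blob by $\strip$ and cut the line $\vt=\pi/2$
into segments of a small fixed length. Suppose the image of a segment contains
a wide point, with conformal radius $r\ge\rho$. By Koebe's theorem this image
has length at most $Cr$, so it meets at most $C(1+r/\eps)\le C(r/\rho)^\zeta$
squares. By the same theorem, the small square in $\strip$ which has the
segment as its midline contributes at least $cr^\zeta$ to $A_k$. These small
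squares do not overlap, so $\sum_{|w|=k}V_w\le C\rho^{-\zeta}A_k$. The lemma now
follows from eq.~(\ref{growth}) and Markov's inequality, since $\zeta>1$.
\end{proof}

\paragraph{Resistances on small scales.}
Below the scale $\eps$ we use the true currents. We need two known results.
First, there are constants $a_L\to\infty$ such that each of the largest clusters
in the rhombus, with its resistance metric divided by $a_L$ and with its
embedding in the plane, converges in law in the Gromov--Hausdorff sense to a
CLE$_6$ gasket with its resistance metric \cite[Thm.~1.1]{dmmy}. Second, let
$d_{\rm path}(x,y)$ be the smallest diameter of a path from $x$ to $y$ in an
interior gasket. Then the resistance is almost surely
$d_{\rm path}(x,y)^{t'+o(1)}$, uniformly as $d_{\rm path}(x,y)\to0$, and the two
metrics induce the same topology (\cite{my}, Thm.~1.2 and the estimates leading
to Prop.~1.5).

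From now on, resistances $R$ and dissipated powers are measured in units of
$a_L$. Fix a small $\delta>0$, and put $s_1=\eps^{1-3\delta}$ and
$s_2=\eps^\delta$. Consider the clusters whose diameter and whose distance from
the boundary of the rhombus exceed some fixed constant. With high probability,
any two sites $x,y$ of such a cluster satisfy
\begin{align}
  R(x,y)&\le\eps^{t'-\delta} &&\text{if an open path of diameter $\le3\eps$
     joins them,} \label{up}\\
  R(x,y)&\ge s^{t'+\delta} &&\text{if $|x-y|\ge s/4$, for $s=s_1,s_2$.}
     \label{low}
\end{align}
Indeed, the number of these clusters is tight, and (\ref{low}) follows directly
from the two results. For (\ref{up}), note that a subsequential limit of the
open paths is a connected subset of the gasket with Euclidean diameter at most
$3\eps$. Any two of its points have $d_{\rm path}\le3\eps$.

By RSW and BK the following also holds with high probability, since it fails
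with probability at most $C\eps^{-2}e^{-cN}$.
\begin{itemize}
\item[(d)] For $s=\eps,s_1,s_2$, no disk of radius $s$ in the rhombus meets
more than $N$ disjoint open paths of diameter at least $s/4$.
\end{itemize}

\begin{proof}[Proof of the theorem]
We may assume $t'>1$. Recall that a flow, after removal of its cycles, is a
positive combination of paths which all follow its direction. Deleting or
shortening some of these paths does not increase the power.

Consider a flow of strength $\phi$ from $x$ to sites at distance at least $s$,
where $s=s_1$ or $s_2$. By (d) and Menger's theorem, there are at most $N$ sites
in the annulus of radii $s/2$ and $s$ around $x$ which together meet all its
paths. One of them receives at least $\phi/N$. Stopping the paths there and
using (\ref{low}), we see that the power of the flow is at least
\be
  \phi^2N^{-2}s^{t'+\delta} .   \label{escape}
\ee

Apply this to the true unit current between two sites $x,y$ as in (\ref{up}).
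Since $s_1^{t'+\delta}\ge\eps^{t'-2\delta}$, the paths which reach distance
$s_1$ from $x$ have total weight at most $N\eps^{\delta/2}<1/2$. We delete them
and normalize. The result is a unit flow from $x$ to $y$ which stays within
distance $s_1$ of $x$ and has power at most $4\eps^{t'-\delta}$. We call it the
local flow.

Next we find a starting point away from $\partial D_0$. Let $z_0$ be the
highest point of $B$. By RSW, with probability at least $c>0$, there are a
closed circuit around $B$ between the radii $1/4$ and $3/8$ and an open circuit
around $z_0$ between the radii $1/32$ and $1/16$. We work on this event,
together with the above events of high probability.

Because of the open circuit, the part of $D_0$ within distance $1/32$ of $z_0$
belongs to one blob of $C_+$. In a smaller fixed neighborhood of $z_0$ the base
of this blob has harmonic measure greater than $1/2$, so this neighborhood lies
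above $\Gamma_+$. The paths whose words begin with $+-$ run below $\Gamma_+$ and
above the geodesic of $D_0$. They therefore meet a fixed vertical segment $J$
in the interior of $B$, and they make up a quarter of all paths. Cover $J$ by
$C/s_2$ disks of radius $s_2/2$. By (d) and Menger's theorem, some site $x_0$
near $J$ lies on a fraction $\phi_0\ge cs_2/N$ of all paths. The cluster of
$x_0$ has diameter at least $c$ and is enclosed by the closed circuit, so
(\ref{up}) and (\ref{low}) apply to it.

Follow each of these paths from $x_0$ until it reaches distance $s_2$. Cut it
into consecutive pieces, starting a new piece whenever the distance from the
start of the current one reaches $\eps$. By (d), at most $CN$ pieces of one path
start in a given square $X$. Replace each piece by the local flow between its
ends, and average over the paths. This gives a unit flow from $x_0$ to sites at
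distance at least $s_2$.

By the triangle inequality, the part of this flow which comes from pieces
starting in $X$ has power at most $C\,(N I(X)/\phi_0)^2\,\eps^{t'-\delta}$. Each
bond is used by at most $C(s_1/\eps)^2$ of these parts. Comparing with
(\ref{escape}) and using Lemma~\ref{overlap}, we obtain
\[
  N^{-2}\eps^{\delta(t'+\delta)}
  \le C\Big(\frac{s_1}{\eps}\Big)^2\frac{N^2}{\phi_0^2}\,
      \eps^{t'-\delta}\sum_XI(X)^2
  \le CN^4\,\eps^{t'-\zeta-10\delta} .
\]
The two outer expressions are not random, and for small $\eps$ and large $L$
our event has positive probability. Letting $\eps\to0$ gives
$t'-\zeta\le10\delta+\delta(t'+\delta)$. Since $\delta$ was arbitrary,
$t'\le\zeta$.
\end{proof}

\section{Conclusion}

We have proved that $t'<1.0467$ on the triangular lattice. This reduces the
distance between the explicit upper bound and the estimate of \cite{grass} from
$0.35$ to about $0.064$. In the bus bar geometry it means that the mean
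resistance of a spanning sample is less than $L^{1.0467}$ for all large $L$.
With the usual scaling relation $t=\nu t'$ and $\nu=4/3$, it corresponds to
$t<1.396$.

The Einstein relations for random walks on the incipient infinite cluster are
proved in \cite[Cor.~1.4]{dmmy}. For the walk dimension and the spectral
dimension they give
\be
  d_w=\frac{91}{48}+t'<2.943,\qquad d_s=\frac{91}{24\,d_w}>1.288 .
\ee
The bound $t'\le4/3$ gives only $d_w<3.230$ and $d_s>1.174$, while the
simulations correspond to $2.878$ and $1.317$.

Our bound does not decide the Alexander--Orbach conjecture $t'=91/96$
\cite{ao}, nor the conjecture $t'=1$. Both are excluded by the simulations of
\cite{grass}. Those simulations were made on the square lattice, for which we
claim no theorem. Convergence of bond percolation on that lattice to SLE$_6$ has
been announced \cite{openai}, and we expect our argument to carry over together
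with that of \cite{dmmy}.

The trial current loses in two evident ways. It never crosses a geodesic, which
costs the factor $2^\tau\approx1.10$ in each generation. It also divides equally
between two halves whose resistances fluctuate. Formally dropping the factor
$2^\tau$ from eq.~(\ref{root}) would give only $1.020$. This suggests that a
proof of $t'<1$ will have to exploit the fluctuations.

\end{document}
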